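\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\F}{{\mathbb F}}
\newcommand{\BBP}{{\mathbb P}}
\newcommand{\BBE}{{\mathbb E}}
\newcommand{\IND}{{\mathbb I}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\CB}{\operatorname{CB}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\pf}{\noindent{\sc Proof. }}
\newcommand{\epf}{\hfill$\Box$\par\medbreak}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\title{Low-error extractors for sums of two independent\\
random variables with subpolynomial entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

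\begin{document}
\maketitle

\begin{abstract}
A sumset extractor is a function that turns the sum $X+Y$ of any two
independent random vectors in $\F_2^n$, each of min-entropy at least $k$,
into nearly uniform bits. We consider the problem of constructing one
explicitly, with negligible error, when $k$ is an arbitrarily small power
of $n$. We solve it, and more generally give a polynomial-time construction
for every $k\geq 2^{C\sqrt{\log n\log\log n}}$, where $C$ is an absolute
constant. The output has at least $k-3\sqrt{k}$ bits and the error is at most
$2^{-k^{1/C}}$. We first use conditioning and data processing to obtain
many almost independent bits from short linear images of the sum. Then we
arrange these images in a tree, in which every subtree either behaves
randomly or can be evaluated with little communication between the two
summands. Finally, a Boolean formula on this tree computes, from $X+Y$
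itself, a seed that can be used to extract from $X+Y$.
The case of polylogarithmic entropy remains open.
\end{abstract}

\section{Introduction}

\subsection{Sumsets, entropy and randomness extraction}

Finite nonempty subsets of an abelian group satisfy
$|A+B|\geq\max\{|A|,|B|\}$, and independent random variables in such a group
satisfy
$$H(X+Y)\geq\max\{H(X),H(Y)\}.$$
This is the simplest of many parallels between sumset estimates and entropy
inequalities; see Li, Gavalakis and Kontoyiannis~\cite{LGK} and the references
there. It says that randomness survives addition. This paper is about
recovering that randomness, as uniform bits, from one sample of $X+Y$ and with
no knowledge of the two laws.

Write $H_\infty(X)=-\log\max_x\BBP(X=x)$ for the min-entropy of $X$.
A function $\Ext:\F_2^n\to\F_2^M$ is a {\em sumset extractor for entropy $k$
with error $\epsilon$} if $\Ext(X+Y)$ is within total variation distance
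$\epsilon$ of uniform whenever $X,Y$ are independent and
$H_\infty(X),H_\infty(Y)\geq k$. It is {\em explicit} if it can be evaluated in
time polynomial in $n$, and the error is {\em negligible} if it is
$n^{-\omega(1)}$.

Sumset sources were introduced by Chattopadhyay and Li~\cite{CL16}. They
include uniform distributions on affine subspaces, pairs of independent
strings, and pairs of independent strings whose coordinates have been
interleaved in an unknown order. A random function is a sumset extractor for
$k=O(\log(n/\epsilon))$~\cite{Mra}. The difficulty is to find an explicit one.

\subsection{Explicit extractors and the error barrier}

Chattopadhyay and Liao~\cite{CL22} constructed sumset extractors for
polylogarithmic entropy with error $n^{-\Omega(1)}$, and X.~Li~\cite{Li23}
reached entropy $O(\log n)$ with constant error. Both follow the two-source
extractor of Chattopadhyay and Zuckerman~\cite{CZ}, whose running time grows
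polynomially in $1/\epsilon$, so neither gives negligible error. Obtaining
negligible error at low entropy is a well-known problem, already for two
independent strings; see, e.g.,~\cite[Section~9]{Li17}.

For a long time, negligible error required entropy rate above $1/2$ for
sumsets~\cite{CG,CL22}, and not far below $1/2$ for two independent
strings~\cite{Bou}. This changed in 2026. Lewko~\cite{Lew} handled two
independent strings of any constant rate. X.~Li~\cite{Li26} obtained error
$2^{-\Omega(n)}$ at any constant rate, for sumsets as well, and he also treated
slightly sub-constant rates. Doron and Goodman, in independent work reported
in~\cite{Li26}, obtained error $2^{-k^\alpha}$ for two independent strings of
entropy $k\geq n^{1-\alpha}$, for some constant $\alpha>0$.

None of these results gives a sumset extractor with negligible error for
entropy $n^\delta$, for every $\delta>0$. We construct one for entropy
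$n^{o(1)}$. At constant rate the error in~\cite{Li26} is smaller than ours, and
we claim no improvement there.

Section~\ref{s:cb} resembles the method of~\cite{LGK}, where extraction is not
considered. That paper controls the entropy of a sum by conditioning in such a
way that the summands are conditionally independent and lose little entropy, as
in its Balog--Szemer\'edi--Gowers theorem, and by using data processing in
place of functional submodularity. We apply two similar steps repeatedly, to each
summand in turn, with total variation in place of mutual information. No theorem
of~\cite{LGK} is needed as a black box. The remaining tools come from
pseudorandomness and are credited where they appear.

\subsection{Outline of main results}

Section~\ref{s:prelim} collects standard facts. The construction occupies
Sections~\ref{s:cb}--\ref{s:main}.

\medskip\noindent
{\bf Conditioning and data processing for sums.}
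In Section~\ref{s:cb} we take several arbitrarily correlated sums
$X_j+Y_j$, each with a short seed and a label. We compute from each an output
which, if that sum and its seed have enough entropy, is nearly uniform given
all the other outputs.

\medskip\noindent
{\bf A tree of linear images.}
In Section~\ref{s:tree} we compress $X+Y$ linearly, in stages, along a tree.
A node is bad if, at that node or at an ancestor, the image of one of the two
summands lies in a certain small set. A good node has few bad children. When
the image of a summand lies in the small set, it has a short description,
however long that image may be.

\medskip\noindent
{\bf A seed computed from the sum.}
In Section~\ref{s:seed} we evaluate a formula of NOR gates along the tree. Its
output $I$ is a short string with two properties. It is spread out, and the
events $\{I=\omega\}$ are almost uncorrelated with every function of $(X,Y)$ that
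has very small discrepancy. Obtaining the two properties together is the main
point of the proof.

\medskip\noindent
{\bf Extractors for sumsets.}
In Section~\ref{s:main} we use $I$ as the seed of a linear extractor, and cube
the result in a finite field. This gives our main result,
Theorem~\ref{t:main}: an explicit sumset extractor for every entropy
$k\geq2^{C\sqrt{\log n\log\log n}}$, with at least $k-3\sqrt k$ output bits and
error $2^{-k^{1/C}}$.

\section{Preliminaries and some prior work}
\label{s:prelim}

All random variables take finitely many values. We write $\log$ for the
logarithm to base~2 and $\ln$ for the natural logarithm. Implied constants are
absolute. The {\em density} of a subset of a finite set is its relative size.

\subsection{Conditioning and data processing}

A random vector $S$ in $\F_2^d$ is {\em $\epsilon$-uniform given $U$} if the
total variation distance between the uniform law and the conditional law of $S$
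given $U$ has mean at most $\epsilon$.

\begin{lemma}\label{l:basic}
\begin{itemize}
\item[{\rm(i)}] If $S$ is $\epsilon$-uniform given $U$ and $S\to U\to U'$ is a
Markov chain, then, for every map $f$, the vector $S+f(U)$ is
$\epsilon$-uniform given any function of $(U,U')$.
\item[{\rm(ii)}] If $X,Y$ are conditionally independent given $T$, and $U$ is a
function of $(T,X)$ or a function of $(T,Y)$, then $X,Y$ are conditionally
independent given $(T,U)$.
\item[{\rm(iii)}] If $\Theta$ takes at most $2^r$ values then, with probability
at least $1-2^{-u}$, the conditional law of $X$ given $\Theta$ has min-entropy
at least $H_\infty(X)-r-u$.
\end{itemize}
\end{lemma}

\pf
Part (i) is the data processing inequality for total variation, together with
the translation invariance of the uniform law. For (ii), restricting one factor
of a product measure leaves a product measure. For (iii), the values of $\Theta$
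with probability less than $2^{-r-u}$ have total probability at most $2^{-u}$,
and conditioning on any other value multiplies probabilities by at most
$2^{r+u}$.
\epf

\subsection{Linear seeded extractors}

A family of linear maps $L_\omega:\F_2^n\to\F_2^r$, indexed by seeds
$\omega\in\F_2^d$, is a {\em linear $(\kappa,\epsilon)$-extractor} if, whenever
$H_\infty(X)\geq\kappa$, the distance of $L_\omega X$ from uniform is at most
$\epsilon$ on average over $\omega$. Seeds can always be padded with bits that
are ignored. We use Trevisan's extractor~\cite{Tre}, with a linear code and with
the weak designs of Raz, Reingold and Vadhan~\cite{RRV}.

\begin{theorem}[\cite{Tre,RRV}]\label{t:rrv}
There is a constant $C_0$ with the following property. If $0<\epsilon\leq1/4$,
$C_0\log^2(n/\epsilon)\leq\kappa\leq n$ and $1\leq r\leq\kappa/4$, then there is
a linear $(\kappa,\epsilon)$-extractor from $\F_2^n$ to $\F_2^r$ with seed length
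$$d\leq \frac{C_0\log^2(n/\epsilon)}{\log(\kappa/r)},$$
which can be evaluated in time polynomial in $n$ and $\log(1/\epsilon)$.
\end{theorem}

The only other result we quote is that an irreducible polynomial of degree $e$
over $\F_{2^f}$ can be found deterministically in time polynomial in $e$ and
$f$~\cite{Sho}.

\subsection{Rectangles and discrepancy}

A {\em rectangle} is a set of pairs $(x,y)$ of the form
${\mathcal A}\times{\mathcal B}$. Intersections of rectangles are rectangles.
Given independent $X,Y$, we identify a set $\Omega$ of pairs with the event
$\{(X,Y)\in\Omega\}$, and we define the {\em discrepancy} of a real function
$\Psi$ of $(x,y)$ by
$$\disc(\Psi)=\max_{\Omega\text{ a rectangle}}\big|\BBE[\Psi\,\IND_\Omega]\big|.$$
If $\rho$ is the indicator of a disjoint union of at most $2^c$ rectangles, then
\begin{equation}\label{e:disc}
\disc(\Psi\rho)\leq2^c\disc(\Psi).
\end{equation}
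The next lemma is a form of Lindsey's bound~\cite{CG}.

\begin{lemma}\label{l:cube}
Let $\pi:\F_{2^W}\to\F_2^M$ be linear and surjective, and let
$\phi:\F_2^M\to[-1,1]$ have mean zero. If $\mu,\nu:\F_{2^W}\to[0,2^{1-W}]$ each
have total mass at most~$1$, then
$$\Big|\sum_{u,v}\mu(u)\nu(v)\,\phi\big(\pi((u+v)^3)\big)\Big|
\leq2^{2-(W-M)/2}.$$
\end{lemma}

\pf
By Parseval and Cauchy--Schwarz, $\phi(\pi(u^3))$ is a linear combination of the
functions $(-1)^{\Tr(\lambda u^3)}$, $\lambda\neq0$, with coefficients of total
absolute value at most $2^{M/2}$. The quadratic form $\Tr(\lambda u^3)$ has polar
form $\Tr((\lambda u+\lambda^2u^4)v^2)$, whose radical has at most four
elements. So the Walsh sums of this form are at most $2^{1+W/2}$ in absolute
value, and hence so is the operator norm of the matrix
$((-1)^{\Tr(\lambda(u+v)^3)})_{u,v}$. Finally,
$\|\mu\|_2\|\nu\|_2\leq2^{1-W}$.
\epf

\section{Conditioning and data processing for sums}
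\label{s:cb}

The object constructed in this section is a {\em correlation breaker with
advice}. The notion is due to Cohen~\cite{Coh} and to Chattopadhyay, Goyal and
Li~\cite{CGL16}, and it builds on alternating extraction~\cite{DP}. Versions for
sums appear in~\cite{CL16,CGL21,CL22}. We need a version in which the different
sums may be arbitrarily correlated, and we give a complete proof of it.

\begin{proposition}\label{p:cb}
Let $\sigma$ be a sufficiently large integer. Let $t,\ell,w$ be positive integers
with $2\ell+1\leq\sigma$ and $(t\sigma)^9\leq w\leq2^\sigma$, and put
$d_0=\sigma^3$, $d_1=(t\sigma)^7$. There are maps
$$\CB_\alpha:\F_2^w\times\F_2^{d_0}\to\F_2^{d_1},\qquad\alpha\in\{0,1\}^\ell,$$
computable in time polynomial in $w$, with the following property.

Let $X,Y$ be independent and let $t'\leq t$. For $0\leq j\leq t'$, let
$(X_j,X_j')$ be a function of $X$ and $(Y_j,Y_j')$ a function of $Y$, both with
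values in $\F_2^w\times\F_2^{d_0}$. Suppose that
$$H_\infty(X_0),\,H_\infty(Y_0)\geq(t\sigma)^9,\qquad
H_\infty(Y_0')\geq d_0-2\sigma,$$
and that $\alpha_j\neq\alpha_0$ for $j\geq1$. Write
$O_j=\CB_{\alpha_j}(X_j+Y_j,X_j'+Y_j')$. Then $O_0$ is $2^{-\sigma}$-uniform
given $(O_1,\dots,O_{t'})$.
\end{proposition}

\pf
Theorem~\ref{t:rrv} gives two linear extractors $L^0,L^1$ from $\F_2^w$ to
$\F_2^{d_1}$, both for entropy $4d_1$. The first has seed length $d_0$ and error
$\epsilon^0=2^{-6\sigma}$. The second has seed length $d_1$ and error
$\epsilon^1=2^{-4\sigma-td_0}$. When $L^0$ is given a longer seed, it reads only
the first $d_0$ bits.

To compute $\CB_\alpha(z,\omega)$, run through the $2\ell+1$ bits $e$ of the
string $(0,\alpha,\bar\alpha)$, where $\bar\alpha$ is the complement of $\alpha$,
and at each step replace $\omega$ by $L^e_\omega z$. Output the final $\omega$.

Run these computations in parallel for all $j$, and let $S_j$ be the current seed
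of the $j$th one. We maintain a random variable $T$ and a set
$J\subset\{1,\dots,t'\}$ such that, after $i$ rounds:
\begin{itemize}
\item[(a)] $T$ has at most $(2i+1)(t+1)d_1$ bits, and $X,Y$ are conditionally
independent given $T$;
\item[(b)] every $S_j$ is a function of $(T,Y)$ if $i$ is even, and of $(T,X)$ if
$i$ is odd;
\item[(c)] if $i\geq1$, then $S_0$ is $3i2^{-2\sigma}$-uniform given $(T,S_J)$,
where $S_J=(S_j)_{j\in J}$.
\end{itemize}
Initially $T=(X'_j)_j$ and $J=\emptyset$. We describe a round that starts with
$i$ even. For odd $i$, exchange the roles of the two summands.

Let $e_j$ be the bit used by the $j$th computation in this round, and let
$\bar S_j$ be the part of $S_j$ that it reads. The new seeds are
$S_j^{\rm new}=A_j+B_j$, where
$$A_j=L^{e_j}_{\bar S_j}X_j,\qquad B_j=L^{e_j}_{\bar S_j}Y_j.$$
Put $T^{\rm new}=(T,(S_j)_j,(B_j)_j)$. This is a function of $(T,Y)$, so (a) and
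(b) persist, by Lemma~\ref{l:basic}(ii). Put
$J^{\rm new}=J\cup\{j:e_j<e_0\}$, and let
$$Q=(\bar S_j)_{j\in J^{\rm new}\setminus J},\qquad
\Theta=\big(T,S_J,Q,(A_j)_{j\in J^{\rm new}}\big).$$
The string $Q$ is empty if $e_0=0$, and it has at most $td_0$ bits if $e_0=1$.

The pair $(S_J,Q)$ is a function of $(T,Y)$, and $\Theta$ is a function of
$(T,S_J,Q,X)$. Two applications of Lemma~\ref{l:basic}(ii) show that $X,Y$ are
conditionally independent given $\Theta$. Also, $\Theta$ has at most
$5(t\sigma)^8$ bits. Call a value $\vartheta$ {\em typical} if it has positive
probability and $X_0$ has min-entropy at least $4d_1$ given $\Theta=\vartheta$. By
Lemma~\ref{l:basic}(iii), $\Theta$ is typical with probability at least
$1-2^{-2\sigma}$.

For typical $\vartheta$, let $\Bad(\vartheta)$ be the set of seeds $\omega$ for
which $L^{e_0}_\omega X_0$, given $\Theta=\vartheta$, is more than $2^{-2\sigma}$
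from uniform. By Markov's inequality it has density at most
$2^{2\sigma}\epsilon^{e_0}$. For all other $\vartheta$, let
$\Bad(\vartheta)=\emptyset$. Given $(\Theta,Y)$, the seed $\bar S_0$ is fixed and
$X_0$ has the same law as it has given $\Theta$. Hence $A_0$ is
$\epsilon'$-uniform given $(\Theta,Y)$, where
\begin{equation}\label{e:round}
\epsilon'=2\cdot2^{-2\sigma}+\BBP\big(\bar S_0\in\Bad(\Theta)\big).
\end{equation}

To bound the last probability, write $\Theta=\vartheta(T,S_J,Q,X)$ and let
${\mathcal B}$ be the union of the sets $\Bad(\vartheta(T,S_J,q,X))$ over all
strings $q$ of the same length as $Q$. Then ${\mathcal B}$ contains $\Bad(\Theta)$
and is a function of $(T,S_J,X)$. Its density is at most $2^{-4\sigma}$ if
$e_0=0$, and at most $2^{-2\sigma}$ if $e_0=1$.

If $i\geq1$, then $S_0\to(T,S_J)\to X$ is a Markov chain. By (c) and data
processing,
$$\BBP(\bar S_0\in{\mathcal B})\leq3i2^{-2\sigma}+2^{-2\sigma}.$$
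If $i=0$, then $e_0=0$, and $S_0$ given $(T,X)$ is a translate of $Y_0'$. So
$\BBP(\bar S_0\in{\mathcal B})\leq2^{2\sigma}2^{-4\sigma}$. In both cases
(\ref{e:round}) gives $\epsilon'\leq3(i+1)2^{-2\sigma}$. Now $B_0$,
$T^{\rm new}$ and the seeds $S_j^{\rm new}$, $j\in J^{\rm new}$, are all
functions of $(\Theta,Y)$. So (c) persists, by Lemma~\ref{l:basic}(i).

For every $j\geq1$ there is a round with $e_0=1$ and $e_j=0$, because
$\alpha_j\neq\alpha_0$. At the end, therefore, $J=\{1,\dots,t'\}$, and the error
in (c) is at most $3\sigma2^{-2\sigma}\leq2^{-\sigma}$.
\epf

\section{A tree of linear images}
\label{s:tree}

In this section we build the linear maps that are applied to $X+Y$. Trees of
shorter and shorter sources were used for dispersers in~\cite{BRSW}. Here each
branching is a linear code.

\subsection{One level of the tree}

The following lemma is the argument of Guruswami, Umans and Vadhan~\cite{GUV} for
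Parvaresh--Vardy codes~\cite{PV}, in the linear form noted by
Cheraghchi~\cite{Che}. We use it over a field much larger than the set of
evaluation points, so that the number of exceptional points does not depend on
the length of a symbol.

\begin{lemma}\label{l:pv}
Let $f,e,r,N$ be positive integers with $N\leq2^f$. There are linear maps
$E_1,\dots,E_N:\F_2^{fe}\to\F_2^{fr}$, computable in time polynomial in
$f,e,r,N$, such that the following holds. If $\cH\subset\F_2^{fr}$ and
$|\cH|<2^r$, then at most $|\cH|$ vectors $x$ satisfy $E_ux\in\cH$ for more than
$er$ values of $u$.
\end{lemma}

\pf
Let $F=\F_{2^f}$, choose distinct $\zeta_1,\dots,\zeta_N\in F$, and choose an
irreducible $P\in F[\zeta]$ of degree $e$. Identify $\F_2^{fe}$ with the field
$F[\zeta]/(P)$. Let $x_i(\zeta)$ be the polynomial of degree less than $e$ that
represents $x^{2^i}$, and put
$$E_ux=\big(x_0(\zeta_u),\dots,x_{r-1}(\zeta_u)\big)\in F^r.$$
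This map is $\F_2$-linear. Write $j_0,\dots,j_{r-1}$ for the binary digits of an
integer $j<2^r$. Counting coefficients, there is a nonzero polynomial
$$\Pi=\sum_{j=0}^{|\cH|}c_j\prod_{i<r}\xi_i^{\,j_i}\in F[\xi_0,\dots,\xi_{r-1}]$$
that vanishes on $\cH$. If $E_ux\in\cH$ for more than $er$ values of $u$, then
$\Pi(x_0(\zeta),\dots,x_{r-1}(\zeta))$ has more roots than its degree, so it is
zero. Reducing modulo $P$ gives $\sum_jc_jx^j=0$, and this equation has at most
$|\cH|$ solutions in a field.
\epf

\subsection{Parameters}

From now on $n$ is sufficiently large, and $m$ is an integer with
\begin{equation}\label{e:m}
2^{3\sqrt{\log n\log\log n}}\leq m\leq n.
\end{equation}
In particular $\log n\leq m^{1/4}$. Put
$$\sigma=m^3,\qquad d_0=\sigma^3,\qquad k_0=m^{10},\qquad n_0=2k_0m.$$
By Theorem~\ref{t:rrv} there is a linear $(k_0,1/4)$-extractor from $\F_2^{n_0}$
to $\F_2^{d_0}$ with seed length $O(\log m)$. List its maps as $G_1,\dots,G_R$, so
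that $R\leq m^{O(1)}$. Put
$$t=m^2R,\quad k_1=(t\sigma)^9+\sigma,\quad s=2k_1,\quad b=s^2m,\quad
a=\lceil\log(bm^3)\rceil,\quad p=2^{-a}.$$
Let $K$ and $K'$ be the largest integers such that
\begin{equation}\label{e:K}
(1-p)^K\geq p,\qquad(1-p)^{K'}\geq1/2,
\end{equation}
and let $N=K^2$. Then $Kp\leq a$ and $4\leq K'\leq K\leq4^a$. All of these integers
are at most $m^{O(1)}$, and $a=O(\log m)$.

Let $D$ be the least positive integer with $sm^D\geq n$, and put $n_j=sm^j$ for
$1\leq j\leq D$. Then $D\leq1+\log n/\log m$, so $N^D\leq n^{O(1)}$. Finally, put
$h=2D+1$ and $\Lambda=20a$. By~(\ref{e:m}),
$$h\log\Lambda\leq\Big(3+\frac{2\log n}{\log m}\Big)\,2\log\log n\leq\log m,$$
so that
\begin{equation}\label{e:depth}
\Lambda^h\leq m.
\end{equation}

\subsection{Good and bad nodes}

Take the complete $N$-ary tree of height $D$, with leaves at height~0. To each
node $v$ of height $j$ we attach a linear map $E_v:\F_2^n\to\F_2^{n_j}$. At the
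root, $E_v$ pads with zeros. The maps of the children of a node $v$ of height $j$
are obtained by composing $E_v$ with the maps of Lemma~\ref{l:pv}. We use
$(f,e,r)=(m^{j-1},sm,s)$ if $j\geq2$, and $(f,e,r)=(m,s,2k_0)$ if $j=1$. In both
cases $er\leq b$. If $u$ is a descendant of $v$, then $E_uz$ is a function of
$E_vz$.

\begin{lemma}\label{l:heavy}
For every random vector $X$ in $\F_2^n$ there are sets $\cH_v^X\subset\F_2^{n_j}$,
one for each node $v$, where $j$ is the height of $v$, such that
$|\cH_v^X|<2^s$ and the following hold whenever $E_vx\notin\cH^X_v$.
\begin{itemize}
\item[{\rm(i)}] If $j=0$, then $\BBP(G_rE_vX=G_rE_vx)\leq2^{1-d_0}$ for some
$r\leq R$.
\item[{\rm(ii)}] If $j=1$, then $\BBP(E_vX=E_vx)\leq2^{-k_1}$.
\item[{\rm(iii)}] If $j\geq1$, then $E_ux\in\cH_u^X$ for at most $b$ children $u$
of $v$.
\end{itemize}
\end{lemma}

\pf
For a leaf $v$, let $\cH_v^X$ consist of all $\xi$ such that
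$\BBP(G_rE_vX=G_r\xi)>2^{1-d_0}$ for every $r$. Each $G_r$ maps $\cH^X_v$ into a
set of density less than $1/2$. If $|\cH_v^X|\geq2^{k_0}$, the uniform law on
$\cH^X_v$ would contradict the extractor property. So $|\cH_v^X|<2^{k_0}$.

Now proceed upwards. Let $\cH_v^X$ consist of the vectors whose image lies in
$\cH_u^X$ for more than $b$ children $u$, and, if $j=1$, also of the vectors taken
by $E_vX$ with probability greater than $2^{-k_1}$. Apply Lemma~\ref{l:pv} to
$\bigcup_u\cH_u^X$. For $j=1$ this is allowed because $N2^{k_0}<2^{2k_0}$, and it
gives $|\cH_v^X|\leq N2^{k_0}+2^{k_1}\leq2^{k_1+1}$. Inductively,
$|\cH_v^X|\leq N^{j-1}2^{k_1+1}$. The lemma applies at every step, since
$N^D2^{k_1+1}<2^s$.
\epf

Fix independent random vectors $X,Y$ in $\F_2^n$ until the end of
Section~\ref{s:seed}. A node $v$ is {\em good} at $(x,y)$ if
$$E_{v'}x\notin\cH_{v'}^X\quad\mbox{and}\quad E_{v'}y\notin\cH_{v'}^Y$$
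for $v'=v$ and for every ancestor $v'$ of $v$. Otherwise it is {\em bad}. The set
of pairs at which a given node is good is a rectangle, and a good node has at most
$2b$ bad children. Let $\Omega_0$ be the rectangle on which the root is good. If
$H_\infty(X),H_\infty(Y)\geq k$, then
\begin{equation}\label{e:root}
\BBP(\Omega_0)\geq1-2^{1+s-k}.
\end{equation}
These notions are used only in the analysis. The construction does not depend on
the laws of $X$ and $Y$.

\section{A seed computed from the sum}
\label{s:seed}

Following~\cite{CZ}, we apply a function that tolerates a few corrupted
inputs~\cite{AL} to bits that are mostly almost independent. The output is only
required to be spread out, as in the condenser of~\cite{BCDT}. The additional
property we need is a bound on its correlation with functions of small
discrepancy. The tree provides this, because the bad inputs can be grouped into
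subtrees whose values are cheap to communicate.

\subsection{The formula}

We define a read-once formula with layers $0,1,\dots,h$. Layer $h$ consists of $m$
output gates. Each has $K'$ children, and each of these is the root of a separate
copy of the tree, modified as follows. The $K^2$ children of every internal node
are split into $K$ groups of size $K$, and an intermediate gate is inserted above
each group. Thus the copies of the nodes of height $j$ form layer $2j$, and the
intermediate gates form the odd layers below $h$. A gate in an even layer
{\em sits at} the node it copies, and an intermediate gate sits at the same node as
its parent. A gate is good if the node at which it sits is good.

The gates in layer 0 are the {\em input gates}, and there are $n^{O(1)}$ of them.
Give the pairs $(g,r)$, with $g$ an input gate and $r\leq R$, distinct labels
$\alpha(g,r)$ of length $\ell=O(\log n)$. Take the maps of
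Proposition~\ref{p:cb} with parameters $\sigma,t,\ell$ and $w=n_1$. If $g$ sits at
the leaf $u$, whose parent is $v$, define
$$U_g(z)=\sum_{r\leq R}\CB_{\alpha(g,r)}(E_vz,\,G_rE_uz),$$
and let $V_g(z)$ be the indicator that the first $a$ bits of $U_g(z)$ vanish. Every
other gate computes the NOR of its children,
$$V_g=\prod_{g'\text{ child of }g}(1-V_{g'}).$$
The values of the output gates form the {\em seed} $I(z)\in\F_2^m$, which is
computable in time $n^{O(1)}$. If $g$ sits at a node $v$ of height at least~1, then
$V_g(z)$ is a function of $E_vz$.

We regard $V_g$ and $I$ as functions of $(x,y)$ by setting $z=x+y$. For a set $A$
of gates we write $V_A=\prod_{g\in A}V_g$, and similarly for other quantities
indexed by gates. For $0\leq i\leq h$ put
$$t_i=m\Lambda^{h-i},\qquad\delta_i=K^{-2t_i}.$$
By~(\ref{e:depth}), $t_0\leq m^2$ and $\delta_0\geq2^{-4am^2}$.

\begin{lemma}\label{l:inputs}
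Let $A$ be a set of at most $t_0$ input gates, and let $\Omega$ be a rectangle on
which they are all good. Then
$\big|\BBE[\IND_\Omega(V_A-p^{|A|})]\big|\leq\delta_0$.
\end{lemma}

\pf
Since $m^2R2^{-\sigma}\leq\delta_0$, by telescoping it is enough to show that
$$\big|\BBE[\IND_\Omega(V_g-p)V_B]\big|\leq R2^{-\sigma}
\qquad\mbox{for }g\in A,\ B\subset A\setminus\{g\}.$$
Let $g$ sit at $u$, with parent $v$. Split $\Omega$ into $R$ rectangles, according
to the least $r$ with $\BBP(G_rE_uY=G_rE_uy)\leq2^{1-d_0}$. Such an $r$ exists by
Lemma~\ref{l:heavy}(i). A piece of probability less than $2^{-\sigma}$ contributes
at most $2^{-\sigma}$.

Condition on any other piece. Then $X,Y$ remain independent. By
Lemma~\ref{l:heavy}(ii), $E_vX$ and $E_vY$ have min-entropy at least
$k_1-\sigma=(t\sigma)^9$, and $G_rE_uY$ has min-entropy at least $d_0-\sigma-1$.
By Proposition~\ref{p:cb}, the $r$th term of $U_g$ is $2^{-\sigma}$-uniform given
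the other terms of $U_g$ and all the terms of $U_{g'}$, $g'\in B$, which number at
most $t$ in total. So $U_g$ is $2^{-\sigma}$-uniform given $V_B$, and this piece
also contributes at most $2^{-\sigma}$.
\epf

\subsection{Switches and inclusion--exclusion}

A {\em system of switches} assigns to each gate $g$ a $\{0,1\}$-valued function
$\rho_g$ of $(x,y)$. It defines new values by
\begin{equation}\label{e:switch}
F_g=\rho_gV_g\ \mbox{ at input gates},\qquad
F_g=\rho_g\prod_{g'\text{ child of }g}(1-F_{g'})\ \mbox{ elsewhere}.
\end{equation}
We always take $\rho_g=1$ at the output gates and $\rho_g=\IND_{\{g\text{ good}\}}$
in the even layers. At the intermediate gates we consider three choices:
\begin{align*}
\rho_g^+&=\IND_{\{g\text{ good}\}},\\
\rho_g^\circ&=\IND_{\{g\text{ good}\}}\prod_{g'\text{ bad child of }g}(1-V_{g'}),\\
\rho_g^-&=\IND_{\{g\text{ and all its children are good}\}}.
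\end{align*}
Write $F^+,F^\circ,F^-$ for the resulting values. By induction on the layer,
$F_g^\circ=\IND_{\{g\text{ good}\}}V_g$ below layer $h$, so on $\Omega_0$ the
outputs of $F^\circ$ are the bits of $I$. Since
$\rho^-\leq\rho^\circ\leq\rho^+$, another induction gives
\begin{equation}\label{e:sandwich}
F^-\leq F^\circ\leq F^+\ \mbox{ in odd layers},\qquad
F^+\leq F^\circ\leq F^-\ \mbox{ in even layers}.
\end{equation}

Call a system {\em rectangular} if, below each output gate, it uses either
$\rho^+$ throughout or $\rho^-$ throughout. Each of its switches is the indicator
of a rectangle. For such a system, let $\widetilde F$ be defined
by~(\ref{e:switch}), with the inputs $V_g$ replaced by independent
Bernoulli$(p)$ variables that are also independent of $(X,Y)$. Given $(X,Y)$, the
values $\widetilde F_g$ in any one layer are independent.

\begin{lemma}\label{l:ideal}
Fix a rectangular system and condition on $(X,Y)=(x,y)$. Every $\widetilde F_g$
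below layer $h$ has mean at most $3p$. If $(x,y)\in\Omega_0$, then every output
has mean within $1/(2m)$ of $1/2$.
\end{lemma}

\pf
Put $\eta_i=6bp\Lambda^i$, so that $\eta_i\leq6/m^2$ for $i\leq h$. Gates with
$\rho_g=0$ have mean zero. We show that a gate in layer $i<h$ with $\rho_g=1$ has
mean $q$ satisfying $|\ln(q/p)|\leq\eta_i$. This is clear for $i=0$.

For $i\geq1$, the gate is good, and at most $2b$ of its $K$ children have switch
zero. Indeed, each such child either is bad or has a bad child, and these bad
gates sit at distinct children of one good node. The mean $q'$ of any other child
satisfies $|\ln(1-q')-\ln(1-p)|\leq4p\eta_{i-1}$. By~(\ref{e:K}),
$|K\ln(1-p)-\ln p|\leq2p$. Hence
$$|\ln(q/p)|\leq4Kp\,\eta_{i-1}+(2b+1)2p\leq4a\eta_{i-1}+6bp\leq\eta_i.$$
On $\Omega_0$ all children of an output gate have switch one, and the same
computation with $K'$ gives $|\ln(2q)|\leq\eta_h$ for its mean $q$.
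\epf

We compare $F$ with $\widetilde F$ by truncated inclusion--exclusion, in the
spirit of~\cite{EGLNV,Bra}. Let $A$ be a set of at most $t_i$ gates in layer
$i\geq1$. Let $A'$ be the set of their children, and put $\tau=t_{i-1}=\Lambda t_i$.
For every system of switches, $F_A=\rho_A\prod_{g\in A'}(1-F_g)$, so Bonferroni's
inequalities give, pointwise,
\begin{equation}\label{e:bonf}
\Big|F_A-\rho_A\sum_{B\subset A',\,|B|<\tau}(-1)^{|B|}F_B\Big|
\leq\sum_{B\subset A',\,|B|=\tau}F_B.
\end{equation}
The same holds for $\widetilde F$. Since $|A'|\leq K\tau/\Lambda$, the set $A'$ has
at most $K^\tau$ subsets of size at most $\tau$. Using also $Kp\leq a$ and
$K\leq4^a$, we have
\begin{equation}\label{e:three}
K^\tau\delta_{i-1}\leq2^{-\tau},\qquad
\binom{|A'|}{\tau}(3p)^\tau\leq\Big(\frac{3eKp}{\Lambda}\Big)^\tau\leq2^{-\tau},
\qquad3\cdot2^{-\tau}\leq\delta_i.
\end{equation}

\begin{lemma}\label{l:compare}
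For every rectangular system, every rectangle $\Omega$, and every set $A$ of at
most $t_i$ gates in layer $i$,
$$\big|\BBE[\IND_\Omega(F_A-\widetilde F_A)]\big|\leq\delta_i.$$
\end{lemma}

\pf
The case $i=0$ is Lemma~\ref{l:inputs}. For $i\geq1$, apply~(\ref{e:bonf}) to both
$F$ and $\widetilde F$. Since $\IND_\Omega\rho_A$ is the indicator of a rectangle,
each $B$ with $|B|<\tau$ contributes at most $\delta_{i-1}$, by induction. Each $B$
with $|B|=\tau$ contributes at most
$\BBE F_B+\BBE\widetilde F_B\leq\delta_{i-1}+2(3p)^\tau$, by induction and
Lemma~\ref{l:ideal}. By~(\ref{e:three}), the total is at most
$3\cdot2^{-\tau}\leq\delta_i$.
\epf

\subsection{The two properties of the seed}

The switches $\rho^\circ$ are not indicators of rectangles, but they are not much
more complicated. Put $c=2smK$, so that $4a\leq c\leq m^{O(1)}$.

\begin{lemma}\label{l:cheap}
Every switch of the system $\rho^\circ$, and the value $F^\circ_g$ of every input
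gate, is the indicator of a disjoint union of at most $2^c$ rectangles.
\end{lemma}

\pf
The switches in even layers and in layer $h$ are indicators of single rectangles.
Suppose next that $g$ is an input gate below a node $v$ of height~1, or an
intermediate gate that sits at such a node. Partition the pairs $(x,y)$ according
to $E_vx$, which has $2^{sm}$ values. On each part, the function in question is the
indicator that $v$ is good, multiplied by a function of $y$.

Now let $g$ be an intermediate gate at a node of height at least~2, and let its
children sit at $u_1,\dots,u_K$. For each $j$, record the value of $E_{u_j}x$ if it
lies in $\cH^X_{u_j}$, and a blank otherwise. Do the same for $y$. This partitions
the pairs into at most $2^{2sK}$ rectangles. On one of these, and where $g$ is good,
the set of bad children is fixed. For a bad child $g'$ at $u_j$, one of $E_{u_j}x$
and $E_{u_j}y$ is fixed, and $V_{g'}$ is a function of their sum. So $1-V_{g'}$
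depends on $x$ alone or on $y$ alone. Hence, on this part, $\rho^\circ_g$ is the
indicator of a rectangle.
\epf

\begin{proposition}\label{p:seed}
For every $\omega\in\F_2^m$ the following hold.
\begin{itemize}
\item[{\rm(i)}] For every rectangle $\Omega\subset\Omega_0$,
$$\BBP(\Omega\cap\{I=\omega\})\leq3\cdot2^{-m}\BBP(\Omega)+2^{-3m}.$$
\item[{\rm(ii)}] If $|\Psi|\leq1$, $\Psi$ vanishes outside $\Omega_0$, and
$\disc(\Psi)\leq2^{-3cm^2}$, then
$$\big|\BBE[\Psi\,\IND_{\{I=\omega\}}]\big|\leq2^{-3m}.$$
\end{itemize}
\end{proposition}

\pf
Note that $t_h=m$ and $2^m\delta_h\leq2^{-3m}$. Let $g_1,\dots,g_m$ be the output
gates.

For (i), take the rectangular system that uses $\rho^+$ below $g_j$ if
$\omega_j=1$, and $\rho^-$ below $g_j$ if $\omega_j=0$. By~(\ref{e:sandwich}), on
$\Omega_0$,
$$\IND_{\{I=\omega\}}\leq\prod_{j:\omega_j=1}F_{g_j}
\prod_{j:\omega_j=0}(1-F_{g_j}).$$
The right side is a signed sum of at most $2^m$ products $F_A$. By
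Lemma~\ref{l:compare}, replacing $F$ by $\widetilde F$ changes its integral over
$\Omega$ by at most $2^m\delta_h$. By Lemma~\ref{l:ideal}, the new integral is at
most $2^{-m}(1+1/m)^m\BBP(\Omega)$.

For (ii), put $\gamma_i=\delta_02^{-c(t_0+\dots+t_i)}$. We claim that, for every set
$A$ of at most $t_i$ gates in layer $i$ and every $\Psi$ with $|\Psi|\leq1$,
\begin{equation}\label{e:claim}
\disc(\Psi)\leq\gamma_i\quad\Rightarrow\quad
\big|\BBE[\Psi F^\circ_A]\big|\leq\delta_i.
\end{equation}
For $i=0$ this follows from Lemma~\ref{l:cheap} and~(\ref{e:disc}). For $i\geq1$
the same two facts give $\disc(\Psi\rho_A^\circ)\leq\gamma_{i-1}$.
Apply~(\ref{e:bonf}) to $F^\circ$. Each $B$ with $|B|<\tau$ contributes at most
$\delta_{i-1}$, by induction. For $|B|=\tau$, (\ref{e:sandwich}) shows that
$F_B^\circ$ is bounded by $F_B^+$ or by $F_B^-$, according to the parity of the
layer. Hence $\BBE F^\circ_B\leq(3p)^\tau+\delta_{i-1}$, by Lemmas~\ref{l:ideal}
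and~\ref{l:compare}. Summing and using~(\ref{e:three}) proves~(\ref{e:claim}).

Finally, $t_0+\dots+t_h\leq2m^2$ and $\delta_0\geq2^{-cm^2}$, so
$\gamma_h\geq2^{-3cm^2}$. On $\Omega_0$, the function $\IND_{\{I=\omega\}}$ is a
signed sum of at most $2^m$ products $F_A^\circ$ of outputs. So (ii) follows
from~(\ref{e:claim}).
\epf

\section{Extractors for sumsets}
\label{s:main}

We now use $I(X+Y)$ as a seed for extraction from $X+Y$. Reusing a source with a
seed obtained from it is an idea of Gabizon, Raz and Shaltiel~\cite{GRS}. In their
setting the seed is nearly independent of the bits it is used to select. Here
Proposition~\ref{p:seed} takes the place of that independence.

\begin{theorem}[Low-error sumset extractor]\label{t:main}
There is an absolute constant $C$ such that, for all sufficiently large $n$ and all
integers $k$ with
$$2^{C\sqrt{\log n\log\log n}}\leq k\leq n,$$
there is a function $\Ext:\F_2^n\to\F_2^M$, where $M=\lceil k-3\sqrt k\,\rceil$,
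with the following property. If $X,Y$ are independent random vectors in $\F_2^n$
with $H_\infty(X),H_\infty(Y)\geq k$, then $\Ext(X+Y)$ is within total variation
distance $2^{-k^{1/C}}$ of uniform. Given $k$ and $z$, the value $\Ext(z)$ can be
computed deterministically in time $n^{O(1)}$.
\end{theorem}

\pf
Since $c\leq m^{O(1)}$, there is an absolute constant $C_1$ such that
$m=\lfloor k^{1/C_1}\rfloor$ satisfies
\begin{equation}\label{e:k}
\sqrt k\geq6cm^2+4.
\end{equation}
Take $C=5C_1$. Then $m$ satisfies~(\ref{e:m}).

First we construct a linear $(k,2^{-m^{1/3}})$-extractor
$L_\omega:\F_2^n\to\F_2^W$, with seeds $\omega\in\F_2^m$ and with $W>k-\sqrt k$.
This is done by the usual concatenation. Suppose $W'\leq k-\sqrt k$ output bits have
been defined. With a fresh seed, append $\lfloor\kappa/4\rfloor$ bits from the
extractor of Theorem~\ref{t:rrv} for entropy $\kappa=k-W'-m$ and error
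$2^{-2m^{1/3}}$. By Lemma~\ref{l:basic}(iii), the source has min-entropy at least
$\kappa$ given the earlier seeds and outputs, except with probability $2^{-m}$.
Each step reduces $k-W'$ by at least an eighth, so there are $O(\log m)$ steps. The
total seed length is $O(m^{2/3}\log m)\leq m$, and the total error is at most
$2^{-m^{1/3}}$.

Identify $\F_2^W$ with $\F_{2^W}$, let $\pi$ be the projection onto the first $M$
coordinates, and define
$$\Ext(z)=\pi\big((L_{I(z)}z)^3\big).$$
This is computable in time $n^{O(1)}$. To bound the error, it is enough to bound
$|\BBE\phi(\Ext(X+Y))|$ for every $\phi:\F_2^M\to[-1,1]$ of mean zero.

For each seed $\omega$, let
$${\mathcal A}_\omega=\{x:\BBP(L_\omega X=L_\omega x)>2^{1-W}\},$$
and define ${\mathcal B}_\omega$ in the same way from $Y$. The probability
$\BBP(X\in{\mathcal A}_\omega)$ is at most twice the distance of $L_\omega X$ from
uniform, so its average over $\omega$ is at most $2\cdot2^{-m^{1/3}}$. Apply
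Proposition~\ref{p:seed}(i) to the rectangles
$\Omega_0\cap\{x\in{\mathcal A}_\omega\}$ and sum over $\omega$. This gives
\begin{equation}\label{e:heavyseed}
\BBP\big(\Omega_0\cap\{X\in{\mathcal A}_I\}\big)\leq6\cdot2^{-m^{1/3}}+2^{-2m},
\end{equation}
and the same bound holds for $Y$ and ${\mathcal B}_I$.

Next, put
$$\Psi_\omega(x,y)=\IND_{\Omega_0}(x,y)\,
\IND_{\{x\notin{\mathcal A}_\omega,\;y\notin{\mathcal B}_\omega\}}\,
\phi\big(\pi((L_\omega x+L_\omega y)^3)\big).$$
Restrict the laws of $X$ and $Y$ to the two sides of any rectangle contained in
$\{x\notin{\mathcal A}_\omega,\,y\notin{\mathcal B}_\omega\}$. Their images under
$L_\omega$ then satisfy the hypotheses of Lemma~\ref{l:cube}. Since
$W-M\geq\sqrt k$, that lemma and~(\ref{e:k}) give
$$\disc(\Psi_\omega)\leq2^{2-\sqrt k/2}\leq2^{-3cm^2}.$$
By Proposition~\ref{p:seed}(ii),
\begin{equation}\label{e:mainterm}
\sum_\omega\big|\BBE[\Psi_\omega\IND_{\{I=\omega\}}]\big|\leq2^{-2m}.
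\end{equation}

Outside the events bounded in~(\ref{e:root}) and~(\ref{e:heavyseed}), we have
$\phi(\Ext(X+Y))=\Psi_I(X,Y)$, and on these events $\Psi_I(X,Y)=0$. Combining those
bounds with~(\ref{e:mainterm}),
$$\big|\BBE\phi(\Ext(X+Y))\big|
\leq2^{1+s-k}+12\cdot2^{-m^{1/3}}+3\cdot2^{-2m}\leq2^{-k^{1/C}},$$
where we used $s\leq\sqrt k$, which follows from~(\ref{e:k}).
\epf

The theorem has the following consequences for sets and for interleaved strings.

\begin{corollary}\label{c:sets}
Let $n,k,C$ be as in Theorem~\ref{t:main}.
\begin{itemize}
\item[{\rm(i)}] There is a set $\Gamma\subset\F_2^n$, with membership decidable in
time $n^{O(1)}$, such that all $A,B\subset\F_2^n$ with $|A|,|B|\geq2^k$ satisfy
$$\bigg|\frac{|\{(x,y)\in A\times B:x+y\in\Gamma\}|}{|A||B|}-\frac12\bigg|
\leq2^{-k^{1/C}}.$$
\item[{\rm(ii)}] Let $Z\in\F_2^n$ be obtained by applying any fixed permutation to
the coordinates of two independent strings, each of min-entropy at least $k$. Then
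$\Ext(Z)$ is within $2^{-k^{1/C}}$ of uniform.
\end{itemize}
\end{corollary}

\pf
For (i), let $\Gamma$ be the set on which the first bit of $\Ext$ is zero. For (ii),
pad each string with zeros in the positions occupied by the other. Then $Z$ is the
sum of the two padded strings.
\epf

\begin{example}
If $X,Y$ are both uniform on one subspace of dimension $k$, then $H(X+Y)=k$. So the
output length in Theorem~\ref{t:main} is optimal up to a term of order $\sqrt k$.
Min-entropy cannot be replaced by Shannon entropy. If $X,Y$ each equal zero with
probability $1/2$ and are otherwise uniform on $\F_2^n$, then both have Shannon
entropy at least $n/2$, but every function of $X+Y$ has an atom of mass at least
$1/4$.
\end{example}

The entropy threshold comes from~(\ref{e:depth}). Each level of the tree shortens
the source by a factor $m$, and multiplies the number of gates that must be
controlled together by a power of $\log m$. Our argument needs $k$ to exceed both
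$m$ and the product of these factors, so it does not reach polylogarithmic entropy.

\medskip\noindent
{\bf Open problem.} Is there an explicit sumset extractor with negligible error for
entropy $(\log n)^{O(1)}$?

\begin{thebibliography}{99}

\bibitem{AL}
M.~Ajtai and N.~Linial. The influence of large coalitions.
{\em Combinatorica}, 13, 1993.

\bibitem{BRSW}
B.~Barak, A.~Rao, R.~Shaltiel, and A.~Wigderson. 2-source dispersers for
$n^{o(1)}$ entropy, and Ramsey graphs beating the Frankl--Wilson construction.
{\em Ann.\ of Math.}, 176, 2012.

\bibitem{BCDT}
A.~Ben-Aroya, G.~Cohen, D.~Doron, and A.~Ta-Shma. Two-source condensers with low
error and small entropy gap via entropy-resilient functions. In {\em RANDOM}, 2019.

\bibitem{Bou}
J.~Bourgain. More on the sum-product phenomenon in prime fields and its
applications. {\em Int.\ J.\ Number Theory}, 1, 2005.

\bibitem{Bra}
M.~Braverman. Polylogarithmic independence fools ${\rm AC}^0$ circuits.
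{\em J.\ ACM}, 57, 2010.

\bibitem{CGL21}
E.~Chattopadhyay, J.~Goodman, and J.-J. Liao. Affine extractors for almost
logarithmic entropy. In {\em FOCS}, 2021.

\bibitem{CGL16}
E.~Chattopadhyay, V.~Goyal, and X.~Li. Non-malleable extractors and codes, with
their many tampered extensions. In {\em STOC}, 2016.

\bibitem{CL16}
E.~Chattopadhyay and X.~Li. Extractors for sumset sources. In {\em STOC}, 2016.

\bibitem{CL22}
E.~Chattopadhyay and J.-J. Liao. Extractors for sum of two sources.
In {\em STOC}, 2022. arXiv:2110.12652.

\bibitem{CZ}
E.~Chattopadhyay and D.~Zuckerman. Explicit two-source extractors and resilient
functions. {\em Ann.\ of Math.}, 189, 2019.

\bibitem{Che}
M.~Cheraghchi. {\em Applications of derandomization theory in coding}.
PhD thesis, EPFL, 2010.

\bibitem{CG}
B.~Chor and O.~Goldreich. Unbiased bits from sources of weak randomness and
probabilistic communication complexity. {\em SIAM J.\ Comput.}, 17, 1988.

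\bibitem{Coh}
G.~Cohen. Local correlation breakers and applications to three-source extractors
and mergers. {\em SIAM J.\ Comput.}, 45, 2016.

\bibitem{DP}
S.~Dziembowski and K.~Pietrzak. Intrusion-resilient secret sharing.
In {\em FOCS}, 2007.

\bibitem{EGLNV}
G.~Even, O.~Goldreich, M.~Luby, N.~Nisan, and B.~Veli\v{c}kovi\'c. Efficient
approximation of product distributions. {\em Random Structures Algorithms}, 13, 1998.

\bibitem{GRS}
A.~Gabizon, R.~Raz, and R.~Shaltiel. Deterministic extractors for bit-fixing
sources by obtaining an independent seed. {\em SIAM J.\ Comput.}, 36, 2006.

\bibitem{GUV}
V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness
extractors from Parvaresh--Vardy codes. {\em J.\ ACM}, 56, 2009.

\bibitem{Lew}
M.~Lewko. The Vinogradov system in finite fields and two-source extractors with
arbitrarily small min-entropy rate. arXiv:2611.34837, 2026.

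\bibitem{LGK}
R.~Li, L.~Gavalakis, and I.~Kontoyiannis. Entropic additive energy and entropy
inequalities for sums and products. arXiv preprint, June 2025.

\bibitem{Li17}
X.~Li. Improved non-malleable extractors, non-malleable codes and independent
source extractors. In {\em STOC}, 2017. arXiv:1608.00127.

\bibitem{Li23}
X.~Li. Two source extractors for asymptotically optimal entropy, and (many) more.
In {\em FOCS}, 2023.

\bibitem{Li26}
X.~Li. Asymptotically optimal two source extractors for arbitrary constant entropy
rate. arXiv:2611.32086, 2026.

\bibitem{Mra}
R.~Mrazovi\'c. Extractors in Paley graphs: a random model.
{\em European J.\ Combin.}, 54, 2016.

\bibitem{PV}
F.~Parvaresh and A.~Vardy. Correcting errors beyond the Guruswami--Sudan radius in
polynomial time. In {\em FOCS}, 2005.

\bibitem{RRV}
R.~Raz, O.~Reingold, and S.~Vadhan. Extracting all the randomness and reducing the
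error in Trevisan's extractors. {\em J.\ Comput.\ System Sci.}, 65, 2002.

\bibitem{Sho}
V.~Shoup. New algorithms for finding irreducible polynomials over finite fields.
{\em Math.\ Comp.}, 54, 1990.

\bibitem{Tre}
L.~Trevisan. Extractors and pseudorandom generators. {\em J.\ ACM}, 48, 2001.

\end{thebibliography}

\end{document}
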